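\documentclass[11pt,letterpaper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,booktabs,parskip}
\usepackage[margin=1in]{geometry}
\usepackage[ruled,vlined,linesnumbered]{algorithm2e}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newcommand{\OPT}{\operatorname{OPT}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\TV}{\operatorname{TV}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\mov}{\operatorname{mov}}
\newcommand{\eps}{\varepsilon}

\title{Capacitated Nonuniform Buy-at-Bulk Network Design:\\
Subpolynomial Approximation with Arbitrarily Small Capacity Violation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
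In capacitated nonuniform buy-at-bulk, also known as multicommodity capacitated fixed-charge network design, each edge of an undirected graph has a buying price, a per-unit rental cost, and a hard capacity. The three parameters are unrelated, and the task is to route given demands concurrently at minimum cost. With exact capacities, even one demand is as hard to approximate as label cover. Polylogarithmic approximations are known when capacities are absent, or when they are all equal and may be exceeded by a logarithmic factor.

We give a deterministic polynomial-time algorithm that allows arbitrary capacities and exceeds them by a factor of only $1+\eps$. On instances of size $N$ with polynomially bounded demand ratio, its cost is at most $2^{O(\sqrt{\log N\log\log N})}\eps^{-O(1)}$ times optimal. The guarantee extends to networks in which every edge has its own arbitrary nondecreasing cost function. Under the Exponential Time Hypothesis, the exponent is optimal up to a factor $O(\log\log N)$. The main ingredient is a black-box reduction: any single-pair algorithm with a large capacity violation can be turned into a multicommodity algorithm with violation $1+\eps$.
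\end{abstract}

\section{Introduction}
A network link has an installation price, a usage cost, and a limit on the traffic it can carry. Installation prices reward merging many demands onto a few links, while capacities force traffic to spread out. When links differ in all three respects, the right amount of merging changes from place to place, and a good flow may merge and split many times between its endpoints.

We study this problem on an undirected graph $G=(V,E)$. Edge $e$ has a \emph{buying price} $b_e\ge0$, a \emph{rental cost} or length $\ell_e\ge0$, and a \emph{capacity} $u_e>0$. There are $h$ requests $(s_i,t_i,\delta_i)$. A \emph{routing} sends $\delta_i$ units of flow from $s_i$ to $t_i$ for every $i$, and flow may be split among paths. If $w_e$ is the total load on $e$, the cost and the \emph{congestion} of the routing are
\begin{align*}
 c(w)=\sum_{e:\,w_e>0}b_e+\sum_{e}\ell_ew_e
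 \qquad\text{and}\qquad \max_e\,w_e/u_e .
\end{align*}
A routing is \emph{feasible} if its congestion is at most one, and $\OPT$ is the least cost of a feasible routing. We write $N=|V|+|E|+h$ and $\Delta=\max_i\delta_i/\min_i\delta_i$. This is the undirected form of a basic model of operations research~\cite{MW84}.

Approximation algorithms are known for two restrictions of the model. Without capacities it is nonuniform buy-at-bulk, for which Chekuri, Hajiaghayi, Kortsarz, and Salavatipour~\cite{CHKS} obtained ratio $O(\log^4h)$ and Gholami and Hajiaghayi~\cite{GH26} obtained $O(\log^2h/(\log\log h)^2)$. With a single capacity common to all edges, Andrews, Antonakopoulos, and Zhang~\cite{AAZ} achieved polylogarithmic cost and congestion, and Antoniadis et al.~\cite{AIKM} made both factors logarithmic. The latter algorithms gather demand into groups whose size is the common capacity. Nagarajan and Wang~\cite{NW} point out that it is unclear how to extend this approach when the size varies across edges. We know of no published algorithm for arbitrary capacities whose cost factor and congestion are both subpolynomial, even for one terminal pair.

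The LP that underlies~\cite{GH26} does not survive the introduction of capacities. Join $s$ to $t$ by $h$ disjoint three-edge paths. The outer edges are free and have capacity one; the middle edges have price one and capacity $h$. Let there be $h$ unit requests from $s$ to $t$. Opening each middle edge to extent $x_e=1/h$ satisfies both the per-request constraints $f_i(e)\le x_e$ and the aggregate constraints $\sum_if_i(e)\le u_ex_e$, at total cost one. Every routing of congestion $\beta$ costs at least $h/\beta$.

Some capacity violation is also unavoidable. Chakrabarty, Krishnaswamy, Li, and Narayanan~\cite{CKLN} showed that with exact capacities the undirected single-pair problem is label-cover hard, which excludes ratio $2^{\log^{1-\eta}N}$ for every fixed $\eta>0$ unless NP has quasi-polynomial algorithms.

\subsection{Main results}
Our main result is that an arbitrarily small violation is enough for a subpolynomial approximation of the general problem.

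\begin{theorem}[Arbitrary capacities]\label{thm:main}
There is a deterministic algorithm that, given a feasible instance and $\eps\in(0,1)$, runs in time polynomial in the input length and $1/\eps$ and returns a routing of congestion at most $1+\eps$ and cost at most $\alpha\cdot\OPT$, where
\begin{align*}
 \alpha=2^{O(\sqrt{\log N\log\log N})}\left(\frac{\log(2\Delta)}{\eps}\right)^{O(1)}.
\end{align*}
\end{theorem}

Scaling the output down gives a solution that obeys every capacity exactly and carries a $1-\eps$ fraction of every demand. The ratio does not depend on the magnitudes of prices, lengths, or capacities. Appendix~\ref{app:lower} shows that under the Exponential Time Hypothesis the product of cost factor and congestion must be $2^{\Omega(\sqrt{\log N/\log\log N})}$. Thus permitting a polylogarithmic violation in place of a fixed $1+\eps$ could improve the exponent by at most a factor $O(\log\log N)$. Table~\ref{tab:comparison} compares the theorem with earlier guarantees. It does not improve their cost factors in the special cases they cover.

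\begin{table}[ht]
\centering\small
\begin{tabular}{@{}llll@{}}
\toprule
Result & Capacities & Cost factor & Congestion\\
\midrule
Gholami--Hajiaghayi~\cite{GH26} & None & $O(\log^2h/(\log\log h)^2)$ & --\\
Andrews et al.~\cite{AAZ} & Equal & polylogarithmic & polylogarithmic\\
Antoniadis et al.~\cite{AIKM} & Equal & $O(\log N)$ & $O(\log N)$\\
Carr et al.~\cite{CFLP} (one pair) & Arbitrary & $O(|E|)$ & $1$\\
This work (Theorem~\ref{thm:main}) & Arbitrary & $2^{O(\sqrt{\log N\log\log N})}\eps^{-O(1)}$ & $1+\eps$\\
\bottomrule
\end{tabular}
\caption{Guarantees for undirected network design with edge costs. The last row assumes $\Delta\le N^{O(1)}$.}
\label{tab:comparison}
\end{table}

Theorem~\ref{thm:main} combines a single-pair algorithm, whose congestion is large, with the following general reduction.

\begin{theorem}[Boosting]\label{thm:boost}
Suppose that single-pair instances of size at most $3N$ can be solved in polynomial time with cost factor $\rho$ and congestion $\rho$. Then multicommodity instances of size $N$ can be solved with congestion $1+\eps$ and cost factor $(\rho\log(N\Delta)/\eps)^{O(1)}$. The reduction is deterministic and takes time polynomial in the input length, $\rho$, and $1/\eps$.
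\end{theorem}

Because the violation is small, we can handle cost functions that are neither concave nor convex and that grow arbitrarily fast.

\begin{theorem}[Arbitrary monotone costs]\label{thm:monotone}
Let every edge have its own nondecreasing cost function $\phi_e$, with $\phi_e(0)=0$ and rational or infinite values, given by an evaluation oracle. In deterministic time polynomial in the input length and $1/\eps$, one can find a routing with load $w$ such that, for the load $w^*$ of every routing,
\begin{align*}
 \sum_e\phi_e\!\left(\frac{w_e}{1+\eps}\right)\le\alpha\sum_e\phi_e(w^*_e),
\end{align*}
where $\alpha$ has the same form as in Theorem~\ref{thm:main}.
\end{theorem}

If $\phi_e(\lambda x)\le\lambda^p\phi_e(x)$ for all $\lambda\ge1$ and some $p\ge1$, the choice $\eps=1/(2p)$ gives a true approximation, with only polynomial dependence on $p$. This covers energy-efficient routing with heterogeneous costs $\sigma_e+\xi_ex^{p_e}$, for which the known ratio $O(\max_e(\sigma_e/\xi_e)^{1/p_e})$~\cite{EKLS,NW} can be polynomial in $N$. Corollary~\ref{cor:unsplit} gives versions for unsplittable routing. All of our results concern costs and capacities on edges.

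\subsection{Related work}

\paragraph{Buy-at-bulk and soft capacities.}
If an edge may be bought repeatedly, its cost is within a factor two of an affine function, and the algorithms of~\cite{CHKS,GH26} apply. They also allow node costs. The earlier bound $\exp(O(\sqrt{\log n\log\log n}))$ of Charikar and Karagiozova~\cite{CK05} for that problem has the same shape as ours. There it was later improved to a polylogarithm, which Appendix~\ref{app:lower} rules out for hard capacities.

\paragraph{Fixed-cost flow and energy-efficient routing.}
Carr et al.~\cite{CFLP} and Chakrabarty et al.~\cite{CCKK} use knapsack-cover inequalities for capacitated problems in which requirements are met one at a time. For one pair, their model is ours with zero lengths. Hajiaghayi, Khandekar, Kortsarz, and Nutov~\cite{HKKN} give a bicriteria algorithm for a bipartite special case. Krishnaswamy, Nagarajan, Pruhs, and Stein~\cite{KNPS} treat equal node capacities with polylogarithmic cost and congestion.

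\paragraph{Hierarchies with length bounds.}
Our forests follow R\"acke's hierarchical decompositions~\cite{Raecke,HHR}, in which a product demand is routed for each cluster. Haeupler, Hershkowitz, and Zuzic~\cite{HHZ} introduced the use of padded vertices in hop-constrained tree embeddings. Fractional cuts that lengthen edges, and their analysis through exponentially weighted neighborhoods, come from the length-constrained expander decompositions of Haeupler, R\"acke, and Ghaffari~\cite{HRG}. Nested hierarchies of such cuts appear in~\cite{HLRS}. Section~\ref{sec:forests} combines these ideas and proves the statement we need directly.

\paragraph{Cut-matching games and boosting.}
Section~\ref{sec:mixer} adapts the cut-matching game of Khandekar, Rao, and Vazirani~\cite{KRV}, with the entropy potential of Khandekar et al.~\cite{KKOV}; see~\cite{HHG} for a version with hop bounds. The outer loop is the multiplicative-weights method~\cite{PST}. Sherman~\cite{Sherman} turns coarse congestion estimates into nearly optimal undirected flows. In our setting the support of the flow must also be paid for.

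\subsection{Technical overview}
Multiplicative weights places tolls $y_e$ on the edges, with total volume $\sum_ey_eu_e\le1$. It tolerates rounds of large congestion, but in each round it needs a cheap routing whose total toll exceeds that of the optimum by at most $\eps$. A multiplicative approximation of the toll is useless here, so the main task is to obtain this additive guarantee.

We first buy every edge whose price is small compared with its toll volume. The other edges may then be treated as toll-free. For each scale $r$, we give the endpoints of each bought edge a portal weight $y_eu_e/r$. The total portal weight is $O(1/r)$. Without knowing the optimum, we build a \emph{mixer} for these portals by repeated calls to the single-pair algorithm. For every cheap family of paths of toll at most $r$ between portals, the mixer can replace all paths except for a total weight of $O(\gamma/r)$. Each replacement has toll at most $\chi r$, and an entropy argument shows that $\chi$ does not depend on $\gamma$.

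In the analysis, we cut the optimal paths into nested blocks of toll at most $r,2r,4r,\ldots$. Portions on bought edges are kept exactly. A block containing an unbought edge is offered to the mixer of its scale, and if it is rejected, its parent block is offered to the next mixer. Only weight $O(\gamma/r)$ reaches scale $r$, so each scale adds toll $O(\gamma\chi)$. A small $\gamma$ gives the additive guarantee.

The single-pair algorithm repeatedly multiplies the unit of flow by a factor $q$. Edges that are too small for the new unit are represented by forests whose edges carry whole units. Each step loses a polylogarithmic factor $\Gamma$, while a suitable cost measure ensures that $q$ is lost only once. After $L\approx\log_qN$ steps the demand is one unit and a shortest path is optimal. Balancing $q$ against $\Gamma^L$ gives the stated ratio.

\paragraph{Organization.}
Section~\ref{sec:model} fixes notation and tools. Section~\ref{sec:algorithm} describes the boosting algorithm, Section~\ref{sec:mixer} builds the mixers, and Section~\ref{sec:round} proves Theorem~\ref{thm:boost}. Sections~\ref{sec:forests} and~\ref{sec:lifting} develop the single-pair algorithm. Section~\ref{sec:final} sets its parameters and proves Theorems~\ref{thm:main} and~\ref{thm:monotone}. Appendix~\ref{app:lower} contains the lower bound.

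\section{Model and basic tools}\label{sec:model}
Graphs may have parallel edges but no loops, all data are rational, and $s_i\ne t_i$. Put $n=|V|$, $m=|E|$, and $D=\sum_i\delta_i$. We may assume $u_e\le D$, and that $N$ exceeds any given absolute constant. Throughout,
\begin{align*}
 \mu=\lceil\log_2N\rceil^2.
\end{align*}
A routing is a family of weighted simple paths. Shortening a walk to a simple path increases no load, and we do so without comment. A \emph{partial routing} sends $(1-\xi_i)\delta_i$ units for request $i$, where $\xi_i\in[0,1]$. The cost $c$ is monotone and subadditive, and $c(\lambda w)\le\lambda c(w)$ for $\lambda\ge1$. Optimizing a linear function over partial routings with a prescribed support and linear load constraints is a polynomial-size LP.

\begin{definition}[Single-pair routine]
A \emph{routine of quality $\rho$}, for an integer $\rho\ge1$, is a polynomial-time algorithm that receives a one-request instance and a budget $C>0$. Whenever a feasible routing of cost at most $C$ exists, it returns a routing of cost at most $\rho C$ and congestion at most $\rho$.
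\end{definition}

Pseudometrics below may take the value $\infty$. A point is \emph{$r$-padded} in a partition if its closed ball of radius $r$ lies in its own part. The next lemma is a form of standard ball growing~\cite{AP}.

\begin{lemma}[Padded families]\label{lem:padding}
Given $r>0$ and pseudometrics $d_1,\ldots,d_k$ on the same set of at most $2^\mu$ points, one can compute in polynomial time $2\mu$ tuples of partitions $(\Pi_1,\ldots,\Pi_k)$ with the following properties. Every part of $\Pi_i$ has $d_i$-diameter at most $40k\mu r$. For any two distinct points, there is a tuple in which both are $r$-padded in $\Pi_i$ under $d_i$ for all $i$.
\end{lemma}
\begin{proof}
First fix one pseudometric and nonnegative integer point weights of total at most $2^{2\mu}$. Put $\eta=1/(4k)$. Initially all points are unassigned and undecided. While some undecided point $x$ has positive weight, let $\omega_j$ be the weight of the undecided points within distance $2jr$ of $x$, and take the least $j\ge0$ with $\omega_{j+1}\le(1+\eta)\omega_j$. Since $\log_2(1+\eta)\ge\eta$, we have $j\le8k\mu$. Make a new part from the unassigned points within distance $(2j+1)r$ of $x$, and declare all points within distance $(2j+2)r$ decided. At the end, make each unassigned point a singleton.

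The diameter bound is immediate. An undecided point is always farther than $r$ from every existing part, so the points counted by $\omega_j$ become padded. Hence unpadded points have at most an $\eta$ fraction of the weight.

Now weight each point by the number of still unhandled pairs containing it, and apply this procedure to each $d_i$. Points that are unpadded in some partition have at most a quarter of the weight, so at least half of the remaining pairs are handled. After $2\mu$ repetitions no pair remains.
\end{proof}

\begin{corollary}[Separating pairs]\label{cor:separate}
Put $\theta=1/(80\mu)$. For a pseudometric on at most $2^\mu$ points, one can compute at most $2\mu^2$ pairs of sets $(X,X')$, each at distance greater than $\theta$, such that any two points at distance greater than $1/2$ lie in opposite sets of some pair.
\end{corollary}
\begin{proof}
Apply Lemma~\ref{lem:padding} with $k=1$ and $r=\theta$, and label the parts of each partition by distinct $\mu$-bit strings. For each partition and bit position, let $X$ and $X'$ be the padded points whose parts have bit $0$ and bit $1$, respectively.
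\end{proof}

We use the following theorem only in an existence argument.

\begin{proposition}[R\"acke~\cite{Raecke}; see also~\cite{HHR}]\label{prop:raecke}
For every connected capacitated graph on $n$ vertices, there is a tree whose leaves are the vertices, with the following property. Give each tree edge the capacity of the graph cut defined by the leaves on its two sides. Then every multicommodity demand between leaves that is routable in the tree is routable in the graph with congestion $O(\log^3n)$.
\end{proposition}

\section{The boosting algorithm}\label{sec:algorithm}
Fix a routine of quality $\rho$ and a budget $B>0$. Assume that $1/\eps$ is an integer at least $20$, and set
\begin{gather*}
 H=\mu/\theta^2,\qquad \chi=16\rho H,\qquad r_j=\frac{2^j\eps}{8\chi nD},\qquad
 J=\min\{j:r_j>1/\textstyle\min_i\delta_i\},\\
 \gamma=\frac{\eps}{32\chi J},\qquad T=\frac{4\rho H\mu^2}{\gamma},\qquad
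 W=1+2JT,\qquad \Theta=8\rho TJ,\qquad K=\frac{2W\Theta}{\eps}.
\end{gather*}
Here $J=O(\log(N\Delta\rho/\eps))$, so $T$, $W$, $\Theta$, and $K$ are integers bounded by $(\rho\log(N\Delta)/\eps)^{O(1)}$.

\subsection{One round}
For vertex weights $\pi\ge0$, write $|\pi|=\sum_v\pi(v)$. A weighted family of paths or vertex pairs \emph{respects} $\pi$ if the members with an endpoint at $v$ have total weight at most $\pi(v)$, for every $v$. Given $y\in\mathbb Q_{\ge0}^E$, the \emph{toll} of a path $P$ is $y(P)=\sum_{e\in P}y_e$. Section~\ref{sec:mixer} proves the following lemma.

\begin{lemma}[Mixer]\label{lem:mixer}
Given $y$, $\pi$, and $r>0$, the procedure \textsc{BuildMixer} computes a vector $g\ge0$ on the edges and a set of \emph{close} vertex pairs such that:
\begin{enumerate}
\item[(a)] $g\le2Tu$ and $c(g)\le8\rho TB$.
\item[(b)] Every $\pi$-respecting demand on close pairs can be routed with load at most $g$ and average toll at most $\chi r$ per unit.
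\item[(c)] Consider any $\pi$-respecting family of paths, each of toll at most $r$, with congestion at most one and cost at most $B$. Its paths whose endpoints are not close have total weight at most $\gamma|\pi|$.
\end{enumerate}
\end{lemma}

\begin{definition}[Toll system and charge]
A \emph{toll system} consists of edge tolls $y_e\ge0$ and request penalties $z_i\ge0$ with $\sum_ey_eu_e+\sum_iz_i\delta_i=1$. The \emph{charge} of a partial routing $(w,\xi)$ is $y\cdot w+\sum_iz_i\delta_i\xi_i$.
\end{definition}

A feasible routing has charge at most $y\cdot u$. Algorithm~\ref{alg:round} nearly matches this bound with a cheap partial routing.

\begin{algorithm}[ht]
\small
\KwIn{A toll system $(y,z)$.}
\KwOut{A partial routing $(w,\xi)$.}
\caption{TolledRound: buy mixers at all scales, then route}\label{alg:round}
$A\gets\{e:b_e\le KBy_eu_e\}$; set $\hat y_e=y_e$ on $A$ and $\hat y_e=0$ elsewhere\;
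\For{$j=0,\ldots,J-1$}{
 $\pi_j(v)\gets\sum_{e\ni v}\hat y_eu_e/r_j+\sum_{i:\,z_i\ge r_j,\ v\in\{s_i,t_i\}}\delta_i$ for each $v$\;
 $g_j\gets\textsc{BuildMixer}(\hat y,\pi_j,r_j)$\;
}
$F\gets A\cup\bigcup_j\supp g_j$\;
\KwRet a partial routing of least charge supported on $F$ with $w\le Wu$ and $\ell\cdot w\le(1+\Theta)B$\;
\end{algorithm}

\begin{lemma}[Additive toll guarantee]\label{lem:round}
If $B\ge\OPT$, \textsc{TolledRound} returns a partial routing of cost at most $(K+2\Theta+1)B$, congestion at most $W$, and charge at most $y\cdot u+\eps$.
\end{lemma}

The proof is in Section~\ref{sec:round}.

\subsection{Averaging the rounds}
Keep a weight for every edge and every request, initially one. Put $\eta=\eps/W^2$ and perform $R=\mu W^2/\eps^2$ rounds. In each round, normalize the weights to a probability vector $p$ and call \textsc{TolledRound} with $y_e=p_e/u_e$ and $z_i=p_i/\delta_i$. The \emph{violation} of edge $e$ is $w_e/u_e-1$, and that of request $i$ is $\xi_i$. Round every violation up to a multiple of $\eps$, and multiply the corresponding weight by $1+\eta x$, where $x$ is the rounded violation. Finally, average the $R$ partial routings and scale the flow of each request up to its demand.

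\begin{lemma}[Averaged routing]\label{lem:average}
If $B\ge\OPT$, the result has congestion at most $1+10\eps$ and cost at most $2R(K+2\Theta+1)B$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:round}, the $p$-average of the violations is at most $\eps$, and at most $2\eps$ after rounding. The total weight therefore ends below $Ne^{2\eps\eta R}$. Rounded violations lie in $[-1,W]$, and $\ln(1+x)\ge x-x^2$ for $|x|\le1/2$. So a weight whose rounded violations have mean $\bar x$ ends at least at $e^{\eta R\bar x-\eta^2W^2R}$. Comparing the two bounds gives
\begin{align*}
 \bar x\le2\eps+\eta W^2+\frac{\ln N}{\eta R}\le4\eps .
\end{align*}
The average thus has congestion at most $1+4\eps$ and carries a $1-4\eps$ fraction of each demand. Since $(1+4\eps)/(1-4\eps)\le1+10\eps$, the congestion bound follows. The cost bound follows from subadditivity.
\end{proof}

\section{A deterministic mixer from single-pair flows}\label{sec:mixer}
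If $\pi=0$, return $g=0$. Otherwise call the vertices with $\pi(v)>0$ \emph{portals}, and put $d=\gamma|\pi|/(2\mu^2)$. Every portal $v$ holds a probability distribution $P_v$ on the portals. The distance between portals $v,v'$ is the total variation distance $\TV(P_v,P_{v'})$.

\begin{definition}[Test instance]
For disjoint portal sets $X,X'$, add to $G$ a source $s$ adjacent to $X$ and a sink $t$ adjacent to $X'$. The new edge at $v$ has capacity $\pi(v)$, price zero, and length zero. Each old edge keeps its price and capacity and gets length $\ell_e+By_e/(dr)$. The only request is $(s,t,d)$.
\end{definition}

\begin{algorithm}[ht]
\small
\KwIn{Tolls $y$, portal weights $\pi$, radius $r$.}
\KwOut{The vector $g$ and the close pairs of Lemma~\ref{lem:mixer}.}
\caption{BuildMixer: match portals whose distributions differ}\label{alg:mixer}
$g\gets0$; $P_v\gets$ the point mass at $v$, for each portal $v$\;
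\While{true}{
 Compute the pairs $(X,X')$ of Corollary~\ref{cor:separate} for the current distances\;
 Run the routine with budget $2B$ on the test instance of each pair\;
 \If{no call returns a routing of cost at most $2\rho B$ and congestion at most $\rho$}{
  \KwRet $g$, declaring portals $v,v'$ close if $\TV(P_v,P_{v'})\le1/2$\;}
 Take one such routing, strip $s$ and $t$ from its paths, discard paths of toll above $4\rho r$, and divide all weights by $2\rho$\;
 Let $g'$ be the resulting load and $M(v,v')$ the weight of the paths with endpoints $\{v,v'\}$\;
 $g\gets g+4g'$\;
 Simultaneously set $P_v\gets\bigl(1-\frac{M(v)}{\pi(v)}\bigr)P_v+\sum_{v'}\frac{M(v,v')}{\pi(v)}P_{v'}$, where $M(v)=\sum_{v'}M(v,v')$\;
}
\end{algorithm}

\subsection{Matchings and their random walk}

\begin{lemma}[One matching]\label{lem:matching}
In each completed iteration, $M$ is symmetric and supported on pairs at distance greater than $\theta$. Moreover,
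\begin{align*}
 M(v)\le\pi(v)/2,\qquad \sum_vM(v)\ge d/(2\rho),\qquad g'\le u/2,\qquad c(g')\le2\rho B.
\end{align*}
\end{lemma}
\begin{proof}
Each stripped path joins $X$ to $X'$. The cost bound in the test instance implies that the routing has total toll at most $2\rho dr$. By Markov's inequality, paths of total weight at least $d/2$ are kept, and each is counted at both endpoints. The other bounds follow from the cost and congestion of the routing, including its congestion on the new edges.
\end{proof}

Let $M_1,\ldots,M_a$ be the matchings found so far. The \emph{walk from $v$} takes one step for each of $M_a,M_{a-1},\ldots,M_1$, in this order. In the step for $M$, it moves from its position $x$ to $x'$ with probability $M(x,x')/\pi(x)$, and otherwise stays at $x$. Its final position has law $P_v$. Since $M$ is symmetric, every step preserves the measure $\pi$. Let $\mov(v)$ be the expected number of moves of this walk.

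\begin{lemma}[Entropy pays for moves]\label{lem:entropy}
At all times $\mov(v)\le H$ for every portal $v$. At most $T$ iterations are completed.
\end{lemma}
\begin{proof}
Let $\Ent$ denote entropy with natural logarithms. For distributions $P,P'$ with mean $\bar P$, Pinsker's inequality gives
\begin{align*}
 \Ent(\bar P)-\frac{\Ent(P)+\Ent(P')}2
 =\frac{\mathrm{KL}(P\|\bar P)+\mathrm{KL}(P'\|\bar P)}2\ge\frac{\TV(P,P')^2}{2}.
\end{align*}
The updated $P_v$ is a mixture of $P_v$, with weight $1-2M(v)/\pi(v)\ge0$, and of the means $(P_v+P_{v'})/2$, with weights $2M(v,v')/\pi(v)$. By concavity of entropy and Lemma~\ref{lem:matching}, and by the definition of the walk,
\begin{align*}
 \Ent(P_v^{\rm new})&\ge\Bigl(1-\frac{M(v)}{\pi(v)}\Bigr)\Ent(P_v)+\sum_{v'}\frac{M(v,v')}{\pi(v)}\bigl(\Ent(P_{v'})+\theta^2\bigr),\\
 \mov^{\rm new}(v)&=\Bigl(1-\frac{M(v)}{\pi(v)}\Bigr)\mov(v)+\sum_{v'}\frac{M(v,v')}{\pi(v)}\bigl(\mov(v')+1\bigr).
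\end{align*}
Induction gives $\theta^2\mov(v)\le\Ent(P_v)\le\mu$, which is the first claim. The second identity also shows that an iteration increases $\sum_v\pi(v)\mov(v)$ by $\sum_vM(v)\ge d/(2\rho)$. This sum never exceeds $H|\pi|$, so there are at most $2\rho H|\pi|/d=T$ iterations.
\end{proof}

\subsection{The mixer guarantee}
\begin{proof}[Proof of Lemma~\ref{lem:mixer}]
Part (a) follows from Lemmas~\ref{lem:matching} and~\ref{lem:entropy}.

For (b), let $v,v'$ be close. The measure $\min\{P_v,P_{v'}\}$ has mass at least $1/2$. Thin each of the two walks so that its final position has this measure, scale both by the same factor at most two to obtain unit mass, and join them at their final positions. This sends one unit from $v$ to $v'$ with at most $2(\mov(v)+\mov(v'))\le4H$ moves on average. Realize a move of a matching $M$ by the paths that define $M$ on that pair, in proportion to their weights. Each move has toll at most $4\rho r$, so the average toll is at most $\chi r$.

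For a $\pi$-respecting demand, all walks used are dominated by the walk started from the measure $2\pi$. By stationarity, the mass that moves between $x$ and $x'$ in the step for $M$ is at most $2M(x,x')$ in each direction. That step therefore causes load at most $4g'$, and the total load is at most $g$.

For (c), suppose that paths of weight greater than $\gamma|\pi|$ have endpoints that are not close. In the last iteration, some pair $(X,X')$ separates the endpoints of paths of weight at least $d$. Scale these paths to weight exactly $d$ and extend them to $s$ and $t$. They form a feasible routing of the test instance, of cost at most $B+(B/(dr))\cdot dr=2B$. The routine would have succeeded, contradicting termination.
\end{proof}

\section{Bounding the charge through nested blocks}\label{sec:round}
Assume $B\ge\OPT$, and fix an optimal routing with load $w^*$. We construct a witness for the LP in the last line of Algorithm~\ref{alg:round}. The normalization of a toll system gives
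\begin{align}\label{eq:portal}
 |\pi_j|\le2/r_j\qquad\text{and}\qquad z_i\le1/\delta_i<r_J .
\end{align}

\subsection{Blocks and their activation}
Lay each path of the optimal routing along the real line, so that its edges occupy consecutive half-open intervals of lengths $\hat y_e$. Choose $o$ uniformly in $[0,r_J)$. An edge of the path is \emph{$j$-marked} if its interval meets $o+r_j\mathbb Z$. This has probability at most $\hat y_e/r_j$. There are finitely many marking patterns. Split the path into \emph{strands}, one for each pattern, with weights proportional to their probabilities.

A \emph{$j$-block} of a strand is a maximal nonempty run of edges that are not $j$-marked, and it inherits the weight of the strand. It has $\hat y$-toll at most $r_j$ and lies inside a $(j+1)$-block. An edge outside $A$ is never marked.

\begin{definition}[Active blocks]
Every strand of a request with $z_i<r_0$ is \emph{abandoned}. In the other strands, each $0$-block containing an edge outside $A$ is \emph{active}. An active $j$-block \emph{succeeds} if its endpoints are close in the mixer of scale $j$, and \emph{fails} otherwise. When a $j$-block of request $i$ fails, the $(j+1)$-block containing it becomes active if $z_i\ge r_{j+1}$. If $z_i<r_{j+1}$, the strand is abandoned.
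\end{definition}

By~\eqref{eq:portal}, all active blocks have scales below $J$.

\begin{lemma}[Few blocks reach each scale]\label{lem:blocks}
The active $j$-blocks respect $\pi_j$, and those that fail have total weight at most $2\gamma/r_j$. The active $j$-blocks have total weight at most $nD$ for $j=0$, and at most $4\gamma/r_j$ for $j\ge1$.
\end{lemma}
\begin{proof}
An endpoint $v$ of a $j$-block is either a terminal of its request or an end of a $j$-marked edge of its strand. Each end of a marked edge accounts for at most one block endpoint. Strands in which $e$ is $j$-marked have total weight at most $w_e^*\hat y_e/r_j\le u_e\hat y_e/r_j$, and active $j$-blocks belong to requests with $z_i\ge r_j$. This proves the first claim.

The $j$-blocks of a strand are edge-disjoint, so the active ones have load at most $w^*$. Lemma~\ref{lem:mixer}(c) and~\eqref{eq:portal} bound the failed weight by $2\gamma/r_j$. A strand has at most $n$ blocks of scale zero. For $j\ge1$, every active $j$-block contains a failed $(j-1)$-block, which gives the last bound.
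\end{proof}

\subsection{The witness routing}
\begin{proof}[Proof of Lemma~\ref{lem:round}]
We have $b(A)\le KB$, and Lemma~\ref{lem:mixer}(a) gives $\sum_jc(g_j)\le\Theta B$. Thus $b(F)\le(K+\Theta)B$, and the constraints of the LP imply the cost and congestion bounds. It remains to find a solution of the LP with small charge.

Leave the abandoned strands unrouted. In any other strand, each edge outside $A$ lies in a successful block. Blocks are nested or disjoint, so we can choose disjoint successful blocks that cover all such edges. Replace each chosen $j$-block by its route in the mixer of scale $j$, and keep the remaining edges, all of which lie in $A$. By Lemma~\ref{lem:mixer}(b), the resulting load $w$ is at most $w^*+\sum_jg_j$. It is supported on $F$ and satisfies $w\le Wu$ and $\ell\cdot w\le(1+\Theta)B$.

The kept edges contribute toll at most $y\cdot w^*\le y\cdot u$. By Lemma~\ref{lem:blocks}, the mixer routes have total $\hat y$-toll at most
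\begin{align*}
 \chi r_0\,nD+\sum_{j=1}^{J-1}\chi r_j\cdot\frac{4\gamma}{r_j}\le\frac\eps8+\frac\eps8 .
\end{align*}
A strand abandoned after a failure at scale $j$ has $z_i<2r_j$. Hence the penalties total at most
\begin{align*}
 r_0D+\sum_{j=0}^{J-1}2r_j\cdot\frac{2\gamma}{r_j}\le\frac\eps8+\frac\eps8 .
\end{align*}
Finally, an edge outside $A$ has $y_eu_e<b_e/(KB)$. The toll omitted by $\hat y$ is therefore at most
\begin{align*}
 W\sum_{e\in F\setminus A}y_eu_e\le\frac{W\Theta B}{KB}=\frac\eps2 .
\end{align*}
The charge is at most $y\cdot u+\eps$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:boost}]
An LP on the edges with $b_e=\ell_e=0$ detects and solves the case $\OPT=0$. Otherwise $\OPT$ is a positive rational of polynomial encoding length, so one of polynomially many powers of two satisfies $\OPT\le B\le2\OPT$. Run the algorithm for each candidate and keep the cheapest complete routing of congestion at most $1+10\eps$. Lemma~\ref{lem:average} gives the guarantee after rescaling $\eps$.

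Test instances have size at most $3N$, and the number of calls is polynomial. Rounding the violations keeps the weights of the outer loop at polynomial encoding length. The numbers in a test instance do not depend on the distributions $P_v$, so all matchings have polynomial encoding length. The same then holds for each $P_v$, which comes from a product of at most $T$ transition matrices.
\end{proof}

\section{Forests that preserve capacity and length}\label{sec:forests}
We now turn to the single-pair routine. Set
\begin{align*}
 k=2\mu+1,\qquad S_0=80k\mu,\qquad S=20S_0(\mu+4),\qquad \sigma=512\mu^3S .
\end{align*}

\begin{lemma}[Short forests]\label{lem:forests}
Let $G$ have at most $2^\mu$ vertices and at most $2^\mu$ edges, integer capacities $1\le u_e\le2^\mu$, and lengths $\lambda_e\ge0$. Given $\Lambda>0$, one can compute in polynomial time $2\mu$ forests, each with leaves $V$, height $k$, at most $(k+1)|V|$ nodes, and edge capacities $a_f\ge0$. One can also assign a forest to each vertex pair so that, for every $\kappa>0$:
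\begin{enumerate}
\item[(a)] If weighted paths of length at most $\Lambda$ have congestion at most $\kappa$ in $G$, then the endpoints of each are connected in their assigned forest. Moving every path to that forest puts load at most $\kappa a_f$ on each edge $f$.
\item[(b)] If weighted leaf-to-leaf paths in the forests have loads $x_f\le\kappa a_f$, then the same demands can be routed in $G$ with congestion at most $2k\sigma\kappa$ and total length at most $2S\Lambda\sum_fx_f$.
\end{enumerate}
\end{lemma}

\subsection{Construction}
Put $U=\sum_eu_e\le2^{2\mu}$. We maintain functions $C_0,\ldots,C_k:E\to\mathbb Q_{\ge0}$. The function $C_0$ is identically one. The others start at zero and only increase. Write
\begin{align*}
 |C|=\sum_eu_eC(e),\qquad C_{\ge i}=\sum_{j\ge i}C_j,\qquad c_i=|C_{\ge i}|,\qquad a_i(v)=\sum_{e\ni v}u_eC_{\ge i}(e).
\end{align*}
Let $d_i$ be the shortest-path distance for edge lengths $\lambda_e/\Lambda+C_{\ge i}(e)$. Both $a_i$ and $d_i$ are nonincreasing in $i$, and $a_i(V)=2c_i$.

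Apply Lemma~\ref{lem:padding} to $d_1,\ldots,d_k$ with radius $2$. For each tuple, the \emph{clusters of level $i\ge1$} are the parts of the common refinement of $\Pi_i,\ldots,\Pi_k$. They have $d_i$-diameter at most $S_0$. The clusters of level zero are singletons. Inclusion between consecutive levels defines a forest, and the edge above a level-$i$ cluster $Y$ gets capacity $a_i(Y)$. Assign each vertex pair to a forest in which both vertices are padded at all levels.

For $1\le i\le k$, define a demand on ordered pairs by
\begin{align*}
 Q_i(v,v')=\sum_{Y}\frac{a_{i-1}(v)\,a_{i-1}(v')}{a_{i-1}(Y)},
\end{align*}
where $Y$ ranges over the level-$i$ clusters, in all forests, that contain $v,v'$ and have $a_{i-1}(Y)>0$. This demand is symmetric, and row $v$ sums to at most $2\mu\,a_{i-1}(v)$. Solve the LP that routes $Q_i$ with least congestion, subject to an average length of at most $S\Lambda$ for each pair. It is feasible because $d_i\le S_0\le S$ on the support of $Q_i$. If all $k$ optima are at most $\sigma$, stop.

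Otherwise take a level $i$ with a larger optimum. LP duality gives $y\ge0$ with $\sum_eu_ey_e=1$ and $\sum Q_i(v,v')\psi(v,v')>\sigma$, where $\psi(v,v')$ is the least $y$-cost of a unit $v$--$v'$ flow of average length at most $S\Lambda$. Note that $\psi\le1$, since $u_e\ge1$. Choose $\tau\in\{2^{-1},\ldots,2^{-4\mu}\}$ to maximize $\tau\,Q_i(\psi\ge\tau)$, where the second factor is the total demand of the pairs with $\psi\ge\tau$. Increase each $C_i(e)$ by $Sy_e/\tau$, rounded up to a multiple of $1/U$. Then rebuild the forests and repeat.

\subsection{Bounding the cuts}
\begin{lemma}[Geometric decay]\label{lem:decay}
At all times $|C_i|\le c_{i-1}/4$ for $1\le i\le k$. Consequently $c_0\le2U$ and $c_k\le1$. There are at most $k\mu|V|$ increases.
\end{lemma}
\begin{proof}
The first assertion gives $c_i\le c_{i+1}+c_{i-1}/4$, with $c_{k+1}=0$. Downward induction yields $c_i\le c_{i-1}/2$. Since $c_0=U+c_1$, we get $c_0\le2U$ and $c_k\le2U/2^k\le1$. We prove the first assertion by induction on the number of increases. Only the level being increased needs checking.

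Before an increase at level $i$, the total demand of $Q_i$ is at most $4\mu c_0\le2^{4\mu}$. Also $\psi\le2^{-4\mu}+\sum_\tau\tau\mathbf 1[\psi\ge\tau]$, summing over the $4\mu$ thresholds. The chosen threshold therefore has $\tau\,Q_i(\psi\ge\tau)\ge\sigma/(8\mu)$, and $|C_i|$ grows by at most
\begin{align}\label{eq:growth}
 \frac S\tau+1\le\frac{2S}{\tau}\le\frac{16\mu S}{\sigma}\,Q_i(\psi\ge\tau).
\end{align}

Define $\zeta(v)=\sum_{x\in V}2^{-d_i(v,x)/(10S_0)}$ and $\Phi_i(v)=\log_2\zeta(v)\in[0,\mu]$. These quantities never increase. Consider a pair with $Q_i(v,v')>0$ and $\psi(v,v')\ge\tau$. Before the increase, $d_i(v,v')\le S_0$. Every $v$--$v'$ path has length above $S\Lambda$ or $y$-cost at least $\tau$, so afterwards $d_i(v,v')\ge S$.

For each $x$, consider its terms in the new sums $\zeta^+(v)$ and $\zeta^+(v')$. One of them is at most $2^{-S/(20S_0)}=2^{-\mu-4}$. The other is at most $2^{0.1}$ times its term in the old sum $\zeta(v)$. Since $\zeta(v)\ge1$,
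\begin{align*}
 \zeta^+(v)+\zeta^+(v')\le2^{0.1}\zeta(v)+1/16\le1.14\,\zeta(v).
\end{align*}
The same holds with $\zeta(v')$ on the right. The inequality of arithmetic and geometric means gives $\zeta^+(v)\zeta^+(v')\le\zeta(v)\zeta(v')/2$. Writing $\nabla_v$ for the drop in $\Phi_i(v)$, we have $\nabla_v+\nabla_{v'}\ge1$. Thus
\begin{align*}
 Q_i(\psi\ge\tau)\le\sum_{v,v'}Q_i(v,v')(\nabla_v+\nabla_{v'})\le4\mu\sum_va_{i-1}(v)\nabla_v .
\end{align*}
Insert this in~\eqref{eq:growth} and sum over all increases at level $i$ so far. Each $a_{i-1}(v)$ only grows with time, and the drops at $v$ total at most $\mu$. Hence
\begin{align*}
 |C_i|\le\frac{64\mu^2S}{\sigma}\cdot\mu\cdot2c_{i-1}=\frac{c_{i-1}}4 .
\end{align*}
Each increase lowers $\sum_{i,v}\Phi_i(v)$ by at least one, which bounds their number.
\end{proof}

\subsection{Routing in both directions}
\begin{proof}[Proof of Lemma~\ref{lem:forests}]
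The values $C_i(e)$ are multiples of $1/U$ bounded by $2U$, so Lemma~\ref{lem:decay} gives polynomial running time.

For (a), let $P$ be a path of length at most $\Lambda$ from $v$ to $v'$, and consider its assigned forest. For $i\ge1$, padding and the inequalities $d_j\le d_i$ for $j\ge i$ show that the level-$i$ cluster of $v$ contains its $d_i$-ball of radius $2$. Since $C_{\ge k}(P)\le c_k\le1$, the vertices $v,v'$ have the same root.

Suppose that the forest path uses the edge above a level-$i$ cluster $Y$, say with $v\in Y$ and $v'\notin Y$. We claim that the edges of $P$ with an end in $Y$ have total $C_{\ge i}$-value at least one. This is clear for $i=0$. For $i\ge1$, we must have $C_{\ge i}(P)>1$, as otherwise $d_i(v,v')\le2$. Take the shortest prefix of $P$ with $C_{\ge i}$-value above one. Each of its edges starts within $d_i$-distance $2$ of $v$, and hence in $Y$. This proves the claim. The load on the forest edge is therefore at most $\sum_{e:\,e\cap Y\ne\varnothing}\kappa u_eC_{\ge i}(e)\le\kappa a_i(Y)$.

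For (b), represent a leaf by its point mass, and a cluster $Y$ of level $i\ge1$ by the distribution on $Y$ proportional to $a_{i-1}$. Let $f$ join a level-$i$ cluster $Y$ to its parent $Y^+$, with $x_f>0$. We transport between their distributions in two steps, each a product coupling, through the distribution on $Y$ proportional to $a_i$. For $i=0$ the first step is empty. Since $x_f\le\kappa a_i(Y)$, the amounts sent between $v$ and $v'$ in the two steps are at most
\begin{align*}
 \kappa\frac{a_{i-1}(v)a_i(v')}{a_{i-1}(Y)}\quad(v,v'\in Y)
 \qquad\text{and}\qquad
 \kappa\frac{a_i(v)a_i(v')}{a_i(Y^+)}\quad(v\in Y,\ v'\in Y^+).
\end{align*}
Over all forest edges, the demands at level $i$ are thus dominated by $2\kappa Q_i$. Route them using the final LP solutions. The congestion is at most $2k\sigma\kappa$, and each step has average length at most $S\Lambda$. Concatenating the steps along a leaf-to-leaf path routes its demand.
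\end{proof}

\section{Enlarging the unit of a single-pair flow}\label{sec:lifting}
An \emph{integer instance} has one request $(s,t,d)$, nonnegative integer prices, and positive integer lengths, capacities, and demand. It is \emph{bounded} if all these numbers, $|V|$, and $|E|$ are at most $2^\mu$. An \emph{integral routing} consists of $d$ paths of weight one. For an integer $q\ge2$, put
\begin{align*}
 c_q(w)=\sum_e\bigl(b_e\min\{q,w_e\}+\ell_ew_e\bigr).
\end{align*}
For integral loads, $c(w)\le c_q(w)\le q\,c(w)$.

Let $\beta=O(\mu^3)$ be an integer bound on twice the congestion in Proposition~\ref{prop:raecke} for graphs on at most $2^\mu$ vertices.

\begin{definition}[Lifted instance]
Let $\mathcal I$ be a bounded integer instance whose demand $d$ is divisible by $q$. Put $\lambda_e=b_e+\ell_e$. For every power of two $\Lambda$ with $2\le\Lambda<4|V|\max_e\lambda_e$, compute the forests of Lemma~\ref{lem:forests}. The \emph{lift} $\mathcal I'$ has the request $(s,t,d/q)$ and the following edges:
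\begin{itemize}
\item a copy of each edge $e$, with price $b_e$, length $q\ell_e$, and capacity $\lfloor2u_e/q\rfloor$;
\item each edge $f$ of each forest of scale $\Lambda$, with price zero, length $2qS\Lambda$, and capacity $\lfloor2\beta a_f/q\rfloor$.
\end{itemize}
Forest leaves are identified with the vertices of $\mathcal I$. Capacities above $d/q$ are lowered to $d/q$, and edges of capacity zero are deleted.
\end{definition}

There are at most $2\mu+3$ scales. Fix an integer $\Gamma=\mu^{O(1)}$ that is at least both $2+16kS\beta$ and $2+4(2\mu+3)k\sigma\beta$.

\begin{lemma}[Lifting a routing]\label{lem:lift}
If $\mathcal I$ has a feasible integral routing with load $w$, then $\mathcal I'$ has a feasible integral routing with load $w'$ such that $c_q(w')\le\Gamma c_q(w)$.
\end{lemma}
\begin{proof}
Call $e$ \emph{big} if $w_e\ge q$, and put $\bar w_e=\min\{q,w_e\}$. Apply Proposition~\ref{prop:raecke} to the support of $w$ with capacities $\bar w$, obtaining a tree $\mathcal T$. Add the big edges to $\mathcal T$, with capacities $w_e$. Replacing every other edge of the routing by its tree path gives a feasible $s$--$t$ flow of value $d$ in this graph.

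Consider a tree edge of capacity less than $q$. No big edge crosses its cut, so it is a bridge. The load of $w$ across that cut is less than $q\le d$, so $s$ and $t$ lie on the same side. Such edges can therefore be deleted. All remaining capacities are at least $q$. Divide them by $q$ and round up, which loses at most a factor two. Integrality of maximum flows gives $d/q$ simple $s$--$t$ paths that, with weight $q$ each, have congestion at most two.

These paths consist of big edges and leaf-to-leaf tree paths, which we call \emph{jumps}. By the choice of $\beta$, we can route $q$ units for every jump in $G$, simultaneously, with load at most $\beta\bar w$. If $\bar\lambda_j\ge1$ is the average $\lambda$-length of the flow for jump $j$, then
\begin{align*}
 \sum_jq\bar\lambda_j\le\beta\sum_e\lambda_e\bar w_e\le\beta c_q(w).
\end{align*}
Let $\Lambda_j$ be the power of two in $[2\bar\lambda_j,4\bar\lambda_j)$. Discard the paths longer than $\Lambda_j$ from the flow for $j$, and scale the rest by at most two to restore its value. The load is now at most $2\beta u$.

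By Lemma~\ref{lem:forests}(a), each jump $j$ can be replaced by one path in a forest of scale $\Lambda_j$, so that at most $2\beta a_f/q$ jumps use an edge $f$. A big edge is used at most $2w_e/q$ times; replace it by its copy. These counts are integers, so the rounded capacities are respected. After shortening to simple paths, no load exceeds $d/q$. Finally,
\begin{align*}
 c_q(w')\le\sum_{e\text{ big}}(qb_e+2\ell_ew_e)+\sum_j2k\cdot2qS\Lambda_j\le(2+16kS\beta)\,c_q(w).
\end{align*}
\end{proof}

\begin{lemma}[Projecting a routing]\label{lem:project}
Let $\kappa\ge1$ be an integer. From an integral routing of $\mathcal I'$ with congestion at most $\kappa$, one can compute in polynomial time an integral routing of $\mathcal I$ with congestion at most $\Gamma\kappa$ and no greater cost $c$.
\end{lemma}
\begin{proof}
Let $w'$ be the given load, and let $F'$ be the set of edges whose copies are used. Give each path weight $q$, and split it into copies and leaf-to-leaf forest paths. The copies put load at most $2\kappa u_e$ on $e$. A forest edge has load at most $2\beta\kappa a_f$. Applying Lemma~\ref{lem:forests}(b) at each scale gives an $s$--$t$ flow of value $d$ in $G$ with load at most $\Gamma\kappa u$.

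Charge $\ell_e$ per unit on $F'$ and $\lambda_e$ per unit elsewhere. By the choice of lengths in $\mathcal I'$, this flow has linear cost at most $c(w')-b(F')$. Compute an integral minimum-cost flow for these unit costs and the integer capacities $\Gamma\kappa u_e$. Its linear cost pays for all rental and for buying every used edge outside $F'$. Its cost $c$ is therefore at most $c(w')$.
\end{proof}

\section{Parameter choice and consequences}\label{sec:final}

\begin{lemma}[Single-pair routine]\label{lem:routine}
Single-pair instances of size at most $N$ have a deterministic routine of quality $2^{O(\sqrt{\log N\log\log N})}$.
\end{lemma}
\begin{proof}
Choose an integer $L=\Theta(\sqrt{\log N/\log\log N})$ and put $q=\lceil N^{1/L}\rceil$, so that $m\le q^L\le N^2$. Let $\delta$ be the demand and $\nu=\delta/(2q^L)$. Suppose that a feasible routing of cost at most $C$ exists. We may take it to have at most $m$ paths. Rounding their weights down to multiples of $\nu$ loses at most $\delta/2$, so it contains $q^L$ paths of weight $\nu$.

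Use $\nu$ as the unit of flow: take demand $q^L$, lengths $\nu\ell_e$, and capacities $\min\{q^L,\lfloor u_e/\nu\rfloor\}$. Delete edges of capacity zero and edges whose price or new length exceeds $C$. Round prices and lengths up to positive multiples of $C/(mq^L)$, and use this as the unit of cost. The result is an integer instance with numbers at most $N^3$. It has a feasible integral routing whose cost, in the original unit, is at most $3C$.

Lift this instance $L$ times. Each lift multiplies $|V|+|E|$ by at most $\mu^{O(1)}$, and the largest price or length by at most $q|V|\mu^{O(1)}$. Hence all graphs have size at most $N^2$ and all numbers are at most $N^{O(L)}\le2^\mu$. Every instance is therefore bounded, and the lifts take polynomial time.

The last instance has demand one, so a shortest path under $b+\ell$ is optimal for it. By Lemma~\ref{lem:lift} and $c\le c_q\le qc$, this path costs at most $3q\Gamma^LC$. Project it back using Lemma~\ref{lem:project}, and give each resulting path weight $2\nu$. The routing obtained has congestion at most $2\Gamma^L$ and cost at most $6q\Gamma^LC$. Both $q$ and $\Gamma^L$ are $2^{O(\sqrt{\log N\log\log N})}$.
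\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Theorem~\ref{thm:boost} to the routine of Lemma~\ref{lem:routine} for size $3N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:monotone}]
Assume $\eps\le1/2$. Put $x_j=(1+\eps)^j\eps\min_i\delta_i/m$, and let $\bar\jmath=O(\eps^{-1}\log(N\Delta/\eps))$ be the least index with $x_{\bar\jmath}\ge D$. Replace $e$ by parallel edges $1,\ldots,\bar\jmath$ of length zero. Edge $j$ has price $\phi_e(x_{j-1})$ and is omitted if this is infinite. Choose capacities so that the first $j$ edges have total capacity $x_j$. Multiply every demand by $1-\eps$.

Take any routing $w^*$ of finite cost. Without increasing loads, we may assume that each request uses at most $m$ paths. Delete the paths of weight below $x_0$. Every request keeps a $1-\eps$ fraction of its flow, and every nonzero load lies in some interval $[x_{j-1},x_j]$. Buying the first $j$ parallel edges for such a load shows that the new instance has optimum at most $\bar\jmath\sum_e\phi_e(w_e^*)$.

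Apply Theorem~\ref{thm:main}, and divide the resulting flow by $1-\eps$. If $j$ is the largest index used for $e$, then $w_e\le(1+\eps)^2x_{j-1}/(1-\eps)$, and we have paid at least $\phi_e(x_{j-1})$. The instance has size at most $N\bar\jmath$, which changes $\alpha$ by a factor $\bar\jmath^{\,O(1)}$. Rescaling $\eps$ finishes the proof. If the new instance is infeasible, every routing has infinite cost and any output suffices.
\end{proof}

\begin{corollary}[Unsplittable routing]\label{cor:unsplit}
The following are achievable in randomized polynomial time, with constant success probability and one path per request.
\begin{enumerate}
\item[(a)] If $\max_i\delta_i\le\min_eu_e$, cost $O(\alpha)\OPT$ with congestion $O(\log N/\log\log N)$. The congestion is $1+O(\eps)$ if $\max_i\delta_i\le\eps^2\min_eu_e/\log N$.
\item[(b)] For unit demands and nondecreasing costs with $\phi_e(0)=0$ and $\phi_e(\lambda x)\le\lambda^p\phi_e(x)$ for all $\lambda\ge1$, where $p$ is fixed, a $2^{O(\sqrt{\log N\log\log N})}$-approximation of the best unsplittable routing.
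\end{enumerate}
\end{corollary}
\begin{proof}
Let every request choose one of its paths independently, in proportion to the weights~\cite{RT}. For (a), start from Theorem~\ref{thm:main}. The expected cost does not increase, and Chernoff bounds give the congestion. For (b), apply Theorem~\ref{thm:monotone} with $\eps=1/2$ to the functions $\phi_e(\lceil x\rceil)$. With high probability, each sampled load is at most $O(\log N)\lceil2w_e/3\rceil$, which costs a further factor $O(\log N)^p$.
\end{proof}

\section*{AI Acknowledgement}
This paper, including its proofs, was written by an AI system. The proofs have not been formally verified.

\appendix
\section{A nearly matching lower bound}\label{app:lower}
For completeness, we show that the ratio in Theorem~\ref{thm:main} cannot be much smaller. As in the construction of Andrews~\cite{Andrews}, a flow that does not follow a consistent labeling must take a longer path. Hard capacities allow this loss to be compounded by recursion.

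\begin{proposition}\label{prop:lower}
Assuming the Exponential Time Hypothesis, there is a constant $c_0>0$ such that no polynomial-time algorithm achieves cost factor $\alpha$ and congestion $\kappa$ with $\alpha\kappa\le2^{c_0\sqrt{\log N/\log\log N}}$. This holds even for one request and zero lengths.
\end{proposition}
\begin{proof}
We use the PCP and parallel repetition theorems in the following form~\cite{ALMSS,Raz,Feige}. For any $r\ge1$, a 3SAT formula on $n_0$ variables can be converted in time $n_0^{O(r)}$ into a label cover instance on a biregular bipartite graph $(X,Y,\mathcal E)$. If the formula is satisfiable, some labeling satisfies all constraints. Otherwise every labeling satisfies at most $2^{-r}|\mathcal E|$ of them. Take $L=\lceil n_0^{1/4}\rceil$ and $r=3L+9$.

We build two-terminal networks $G_0,\ldots,G_L$ in which the price of each edge equals its capacity. The network $G_0$ is one edge of capacity one. In $G_j$, the source $s$ is joined to a vertex $s'$ with capacity one. For every $x\in X$ and label $a$, there is an edge $s'x$ and a \emph{spoke} from $x$ to a vertex $(x,a)$, each of capacity $1/|X|$. Likewise, for every $y\in Y$ and label $a'$, there is a spoke from $(y,a')$ to $y$ and an edge $yt$, each of capacity $1/|Y|$. Each edge $s'x$ or $yt$ appears once. For every constraint $xy$ and satisfying pair $(a,a')$, join $(x,a)$ to $(y,a')$ by a copy of $G_{j-1}$ with all prices and capacities divided by $|\mathcal E|$.

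If the formula is satisfiable, fix a satisfying labeling and send $1/|\mathcal E|$ through the selected copy of each constraint. By biregularity and induction, $G_j$ carries one unit at price at most $5j+1$.

Suppose the formula is unsatisfiable. We claim that for $j\le L$, a subgraph $F$ of $G_j$ with maximum flow $\varphi$ has price at least $2^j\varphi$. This is clear for $j=0$. Let $j\ge1$, and suppose that $b(F)<2^j\varphi$. Then $F$ contains $ss'$, so $\varphi>2^{-j}$. Call a vertex of $X\cup Y$ \emph{heavy} if $F$ contains more than $2^{j+3}$ of its spokes. The edges $s'x$ and $yt$ at heavy vertices have total capacity less than $\varphi/8$.

Label each other vertex by a uniformly random bought spoke, if it has one. Soundness shows that at most $2^{2j+6-r}|\mathcal E|$ copies have bought spokes of non-heavy vertices at both ends. Together these copies carry at most $2^{2j+6-r}\le2^{-j-3}<\varphi/8$.

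Every simple $s$--$t$ path crosses an odd number of copies. If it crosses only one, it uses the two spokes at the ends of that copy and the corresponding edges $s'x$ and $yt$. Such paths therefore carry less than $\varphi/4$ of a maximum flow. The remaining flow crosses at least three copies, so the flow through the copies totals more than $2\varphi$. By induction their price exceeds $2^{j-1}\cdot2\varphi$, a contradiction.

Request one unit between the terminals of $G_L$. In the unsatisfiable case, every routing of congestion $\kappa$ costs at least $2^L/\kappa$. An algorithm with $\alpha\kappa<2^L/(5L+1)$ thus decides satisfiability. The instance has size $N\le n_0^{O(L^2)}=2^{o(n_0)}$, and $L=\Omega(\sqrt{\log N/\log\log N})$. This proves the proposition.
\end{proof}

\end{document}
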